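\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{theoA}{Theorem~A}
\newtheorem*{corA}{Corollary~A}
\newtheorem*{theoB}{Theorem~B}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\LCD}{LCD}
\DeclareMathOperator{\re}{Re}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\def\Event{{\mathcal E}}
\def\one{{\mathbf 1}}
\def\dd{\partial\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Invertibility of non-Hermitian L\'evy matrices, and universality of their local eigenvalue statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A=(n^{-1/\alpha}\xi_{ij})$ be an $n\times n$ matrix, where the $\xi_{ij}$ are i.i.d.\ complex variables with a non-degenerate power tail of index $\alpha\in(0,2)$. In particular, their variance is infinite. We prove that, for every such $\alpha$ and around every point $z\in\C$, the local correlation functions of the eigenvalues converge to those of the Ginibre ensemble. The entries need not be symmetric or have a density. On the way we show that the eigenvectors with bounded eigenvalues are completely delocalized, and that
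$$\P\{s_n(A-z)\le u/n\}\le n^{\delta}u^2+n^{-B},\qquad u>0,$$
for any $\delta,B>0$ and large $n$. The last estimate rests on the method of diagonal contractions of Rebrova and Tikhomirov.
\end{abstract}

\section{Introduction}

Fix $\alpha\in(0,2)$. We study the $n\times n$ matrix $A=(n^{-1/\alpha}\xi_{ij})$, where the $\xi_{ij}$ are independent copies of a complex random variable $\xi$ such that
\begin{equation}\tag{*}\label{model}
\begin{gathered}
\P\{|\xi|>r\}=r^{-\alpha}+O(r^{-\alpha-\kappa})\mbox{ for some }\kappa>0;\qquad \E\xi=0\mbox{ if }\alpha>1;\\
\mbox{as $r\to\infty$, the law of $\xi/|\xi|$ given $|\xi|>r$ has a weak limit with infinite support.}
\end{gathered}
\end{equation}
After a rescaling, this covers the isotropic $\alpha$-stable law. It also covers discrete laws such as $\P\{\xi=m\}=c|m|^{-2-\alpha}$, $m\in\Z[i]\setminus\{0\}$. Our question is: {\it at the scale of their mean spacing, do the eigenvalues of $A$ behave like those of a Gaussian matrix?}

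At the global scale they do not. Bordenave, Caputo and Chafa\"\i\ \cite{BCC} showed, for entries with a bounded density, that the circular law is replaced by a measure which depends on $\alpha$ and has unbounded support. To describe it, put $\beta:=\alpha/2$, and let $S,S'$ be independent positive variables with Laplace transform $\exp(-\Gamma(1-\beta)s^\beta)$. The function
$$\Theta(\vartheta,r):=\E\Bigl(\frac{S}{r+\vartheta SS'}\Bigr)^{\beta},\qquad \vartheta>0,\ r\ge0,$$
is smooth, since $S$ has all negative moments, and both its partial derivatives are negative. As $\E S^\beta=\infty$, the equation $\Theta(\vartheta,r)=1$ has a unique solution $\vartheta(r)$, which is smooth and decreasing. The limiting density is $\sigma(z)/\pi$, where
$$\sigma(z):=\frac{d}{dr}\,\E\frac{r}{r+\vartheta(r)SS'}\,\Big|_{r=|z|^2}>0.$$
Let
$$\mathcal K(w,w'):=\pi^{-1}\exp\bigl(w\overline{w'}-|w|^2/2-|w'|^2/2\bigr)$$
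be the kernel of the Ginibre point process. Our main result answers the question for all $\alpha$ and all $z$.

\begin{theoA}
Assume \eqref{model}, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $A$. Fix $z\in\C$ and set $\lambda_i':=\sqrt{n\sigma(z)}\,(\lambda_i-z)$. Then for every $k\ge1$ and every continuous compactly supported $F:\C^k\to\R$,
$$\lim_{n\to\infty}\E\sum_{i_1,\dots,i_k\ {\rm distinct}}F(\lambda'_{i_1},\dots,\lambda'_{i_k})
=\int_{\C^k}F(w)\det\bigl(\mathcal K(w_i,w_j)\bigr)_{i,j\le k}\,dw.$$
\end{theoA}

The Ginibre process is determined by its correlation functions, so we obtain

\begin{corA}
For every $z\in\C$, the point process $\sum_i\delta_{\lambda_i'}$ converges in distribution to the Ginibre point process.
\end{corA}

We now compare Theorem~A with earlier work. Tao and Vu \cite{TV} proved local universality for i.i.d.\ matrices whose entries match four Gaussian moments. The matching condition was removed at the edge by Cipolloni, Erd\H os and Schr\"oder \cite{CES}, and in the bulk by Maltsev and Osman \cite{MO}; see \cite{DY} for real entries. Osman \cite{Osman} then obtained bulk universality for complex entries with $4+\eps$ moments. For ratios of two independent matrices, Vianna \cite{Vianna} proved universality at the origin under a second moment assumption. We know of no earlier result on the local eigenvalue statistics of non-Hermitian matrices with infinite variance.

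More is known for symmetric L\'evy matrices, whose global law was established in \cite{BAG}. Aggarwal, Lopatto and Yau \cite{ALY} proved GOE statistics at non-zero energies for $\alpha>1$, and at small energies for almost every $\alpha$. For $\alpha<1$ a localized phase appears at large energies; see \cite{BG,ABL}. Theorem~A shows that the non-Hermitian model has no such transition at any fixed $z$.

\bigskip

The eigenvalues are reached through $\log|\det(A-z)|$, so we need a lower bound on the smallest singular value $s_n(A-z)$. Our second result gives such a bound at the scale $1/n$, and also describes the eigenvectors.

\begin{theoB}
Assume \eqref{model}, and let $r_0,\delta,B>0$. Then for all large $n$,
$$\P\{s_n(A-z)\le u/n\}\le n^\delta u^2+n^{-B}\qquad\mbox{for all }u>0,\ |z|\le r_0.$$
Moreover, with probability at least $1-n^{-B}$, every unit eigenvector $v$ of $A$ with an eigenvalue of modulus at most $r_0$ satisfies $\|v\|_\infty\le n^{-1/2+\delta}$.
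\end{theoB}

The closest earlier result is due to Louvaris \cite{Louvaris}. It gives the limiting law of the smallest singular value, and delocalization of the singular vectors, for real L\'evy matrices without a shift and for almost every $\alpha$.

The proof of Theorem~B follows the scheme of Rudelson and Vershynin \cite{RV}, in which a net argument excludes null vectors with arithmetic structure. The usual net argument needs a bounded operator norm, whereas here $\|A\|$ is of order $n^{1/\alpha}$. Rebrova and Tikhomirov \cite{RT} overcame this obstacle for entries of finite variance. They absorb the large entries into a random diagonal contraction with a controlled determinant, and replace balls by parallelepipeds. The contraction ranges over a small non-random family, so a union bound remains possible. We apply their idea on the image side. Structured vectors are covered by few small cubes, and $A-z$ maps each cube into a parallelepiped. Some sides of this parallelepiped are very long, but only its volume enters the estimate.

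To prove Theorem~A we compare $A$ with a matrix that has a Gaussian component. In \cite{ALY} such a component is created by replacing all small entries with Gaussian ones. We instead reweight the law of the entries on a single dyadic level, lowering the second moment and keeping all other moments up to a high order. This is close in spirit to the reverse heat flow of \cite{EPRSY}. It leaves room for a Gaussian component of almost macroscopic size. For a component that large, the method of Maltsev and Osman needs no multi-resolvent local law.

Our arguments use the non-degeneracy of the angular measure and the power rate in \eqref{model}. In particular, real matrices are not covered.

\bigskip

Section~\ref{level} constructs the modified law, and Section~\ref{flat} contains the resolvent estimates. Theorem~B is proved in Section~\ref{cover}. Section~\ref{gauss} treats Gaussian perturbations of a fixed matrix, and Section~\ref{final} completes the proof of Theorem~A.

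We end with notation. We write $\|\cdot\|$ for the Euclidean and operator norms, $\partial,\bar\partial$ for the Wirtinger derivatives, and $\nabla^l$ for the real derivatives of order $l$. Constants $C,c>0$ may depend on all fixed parameters, but not on $n$, which is always large. An event holds {\it with overwhelming probability} (w.o.p.) if for every $B$ it fails with probability $O(n^{-B})$, uniformly in any parameters that are allowed to vary. We put
$$\Lambda:=(\log n)^{9/\alpha}.$$
We use the standard bounds $\P\{S>v\}=v^{-\beta}+O(v^{-2\beta})$ and $\P\{S\le v\}\le C\exp(-v^{-\beta})$.

\section{Trading one level of the distribution for a Gaussian component}\label{level}

Let $\nu\in(0,1/600)$ be a constant, to be chosen in Proposition~\ref{density}. Set
$$\eps:=n^{-\nu},\qquad t:=\eps^3,\qquad K:=\lceil 3/\nu\rceil,\qquad x:=n^{-1/\alpha}\xi.$$

\begin{lemma}\label{match}
There is a random variable $\hat x$ with the following properties. Its law has density $1+O(\eps)$ with respect to the law of $x$, and this density equals $1$ outside $\{\eps<|u|\le2\eps\}$. For every integrable $f$ which is smooth on $\{|u|\le 2\eps\}$,
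$$\Bigl|\E f(\hat x)-\E f(x)+\frac tn\,\dd f(0)\Bigr|\le Cn^{-4}\max_{|u|\le2\eps}|\nabla^{K+1}f(u)|.$$
\end{lemma}
\begin{proof}
Let $\mu_n$ be $n\eps^\alpha$ times the law of $x/\eps$, restricted to $\{1<|u|\le2\}$. By \eqref{model}, $\mu_n$ converges weakly to the product of $\alpha r^{-\alpha-1}dr$ and the limiting angular measure. The support of the limit contains segments of infinitely many lines, so no non-zero polynomial on $\R^2$ vanishes on it. Hence the Gram matrices in $L_2(\mu_n)$ of the monomials of degree at most $K$ converge to an invertible matrix. We can therefore find real polynomials $P_n$ of degree at most $K$, with bounded coefficients, such that
$$\int QP_n\,d\mu_n=\dd Q(0)\qquad\mbox{whenever }\deg Q\le K.$$
Give $\hat x$ the density $1-t\eps^{\alpha-2}P_n(u/\eps)\one_{\{\eps<|u|\le2\eps\}}$ with respect to the law of $x$. Then $\E Q(\hat x)-\E Q(x)=-\frac tn\dd Q(0)$ for $\deg Q\le K$. The case $Q=1$ shows that we have defined a probability measure. The two laws differ by $O(\eps/n)$ in total variation, so the Taylor remainder of $f$ contributes at most $Cn^{-1}\eps^{K+2}\max|\nabla^{K+1}f|$.
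\end{proof}

Let $g$ be an independent standard complex Gaussian variable, and put
$$\tilde x:=\hat x+\sqrt{t/n}\,g.$$
We call a law {\it admissible} if it is the law of $\hat x$, or a mixture of the laws of $x$ and $\tilde x$.

\begin{lemma}\label{adm}
Let $x^\circ$ have an admissible law.
\begin{enumerate}
\item[(i)] We have $cr^{-\alpha}\le n\P\{|x^\circ|>r\}\le Cr^{-\alpha}$ for $r\ge\eps$. Moreover,
$$\E\min(1,|x^\circ|^2)\le C/n,\qquad |\E x^\circ\one_{\{|x^\circ|\le1\}}|\le C(\log n)/n.$$
\item[(ii)] With $t_0=0$ and some $\gamma>0$, every $f\in C^{K+1}(\R)$ satisfies
\begin{equation}\label{stable}
\bigl|\E f(|x^\circ|^2+t_0/n)-\E f(n^{-1/\beta}S)\bigr|\le Cn^{-1-\gamma}\|f\|_{C^{K+1}}.
\end{equation}
For $x^\circ=\hat x$ this also holds with $t_0=t$ and $\gamma=\gamma_0$, where $\gamma_0>0$ depends only on $\alpha$ and $\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x$, part (i) follows by integrating the tail, using $\E\xi=0$ when $\alpha>1$. The variable $\hat x$ has comparable tails and the same truncated mean. The bounds pass to $\tilde x$ because $\sqrt{t/n}\le \eps n^{-1/2}$ and
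$$\E\tilde x\one_{\{|\tilde x|\le1\}}=\E\hat x\one_{\{|\hat x|\le1/2\}}+O(1/n).$$

For (ii), assume $\|f\|_{C^{K+1}}\le1$ and let $\kappa':=\min(\kappa/2,\beta,(1-\beta)/2)$. For all $v>0$,
$$\bigl|\P\{|x|^2>v\}-\P\{n^{-1/\beta}S>v\}\bigr|\le Cn^{-1-\kappa'/\beta}v^{-\beta-\kappa'}.$$
Truncate both variables at $n^{\kappa'/(2\beta)}$ and integrate by parts. This gives \eqref{stable} for $x$, with $t_0=0$ and $\gamma_0:=\kappa'/2$. By Lemma~\ref{match} and (i),
\begin{align*}
\E f(|\hat x|^2)&=\E f(|x|^2)-\tfrac tn f'(0)+O(n^{-4}),\\
\E f(|\hat x|^2+t/n)&=\E f(|\hat x|^2)+\tfrac tn f'(0)+O(n^{-2}).
\end{align*}
Both claims about $\hat x$ follow. Finally,
$$\E\bigl|f(|\tilde x|^2)-f(|\hat x|^2)\bigr|\le Ct/n+C\,\E\min(1,|x|/\sqrt n)\le n^{-1-c}.\qedhere$$
\end{proof}

\section{Flatness of almost null vectors}\label{flat}

For a square matrix $H$ and $\eta>0$, let
$$G:=\begin{pmatrix}\eta&H\\-H^*&\eta\end{pmatrix}^{-1}=\begin{pmatrix}\widetilde R&-T^*\\T&R\end{pmatrix},$$
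where
$$R=\eta(H^*H+\eta^2)^{-1},\qquad \widetilde R=\eta(HH^*+\eta^2)^{-1},\qquad T=(H^*H+\eta^2)^{-1}H^*.$$
Write $a_i:=\widetilde R_{ii}$ and $b_i:=R_{ii}$. The triple $(a_i,b_i,T_{ii})$ is called the $i$-th {\it block}. For a function $h$ of a block, $\av{h}$ denotes $1/n$ times its sum over all blocks. We put
$$m:=\av a=\av b,\qquad y_a:=\av{a^\beta}^{1/\beta},\qquad y_b:=\av{b^\beta}^{1/\beta},\qquad a^\flat:=\frac a{1+a},\qquad b^\flat:=\frac b{1+b}.$$
The fractional moments $y_a,y_b$ are the order parameters used in \cite{BAG,BCC,BG}. In this section $A$ has i.i.d.\ entries with an admissible law, and $H=A-z$. Our aim is the following estimate.

\begin{prop}\label{local}
Let $r_0,\delta>0$. W.o.p., for all $|z|\le r_0$ and $n^{-1+\delta}\le\eta\le1$,
$$\av{a^\flat},\av{b^\flat}\ge c,\qquad y_a,y_b\le C,\qquad \max_i\max(a_i,b_i)\le\Lambda.$$
The last bound also holds if a prescribed entry of $A$ is replaced with a prescribed number. The bound on the $b_i$ also holds if a prescribed row of $H$ is replaced with zero.
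\end{prop}

We need four deterministic facts.
\begin{enumerate}
\item[(G1)] $\|G\|\le1/\eta$ and $G+G^*=2\eta G^*G=2\eta GG^*$. In particular, $\|G\|_{HS}^2=2nm/\eta$.
\item[(G2)] $\eta a_i$ is non-decreasing in $\eta$, and $a_i/\eta$ is non-increasing. The same holds for $b_i$.
\item[(G3)] Suppose we alter $k$ rows of $H$, or delete the rows and columns with $k$ given indices. Then the remaining blocks change by at most $Ck/\eta$ in total. Indeed, after padding with zeros, the two resolvents differ by a matrix of rank $O(k)$ and norm at most $2/\eta$.
\item[(G4)] Let $X$ and $Y$ be the $i$-th row and column of $H$ without the diagonal entry. Mark by a prime the objects attached to the minor without the index $i$. The Schur complement formula gives
\begin{equation}\label{schur}
(a_i,b_i,T_{ii})=\frac{(q,\;p,\;-\bar\zeta)}{pq+|\zeta|^2},
\end{equation}
where
$$p=\eta+XR'X^*,\qquad q=\eta+Y^*\widetilde R'Y,\qquad \zeta=-H_{ii}+XT'Y.$$
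In particular, $a_i\le1/p$, $b_i\le1/q$ and $|T_{ii}|\le(pq)^{-1/2}$.
\end{enumerate}

\begin{lemma}\label{ball}
Let $R$ be a fixed positive semidefinite matrix of size at most $n$, with $\|R\|\le n^{1-\delta}$ and with $R_{jj}\ge c$ for at least $cn$ indices $j$. Let $X$ have independent coordinates, all but at most one of which have an admissible law. Then $XRX^*\ge4/\Lambda$ w.o.p.
\end{lemma}
\begin{proof}
Put $r:=(\log n)^{-4/\alpha}$, $L:=\lceil\log^2n\rceil$ and $\rho_j:=R^{1/2}e_j$. Then $XRX^*=\|\sum_j\bar X_j\rho_j\|^2$. By Lemma~\ref{adm}(i), an admissible coordinate can be sampled as follows. With probability $c_1r^{-\alpha}/n$ it is {\it marked}. In that case a fair coin chooses between two random values, one of modulus at most $r$ and one of modulus greater than $2r$. Otherwise it is drawn from the remaining part of the law.

Split the admissible indices with $R_{jj}\ge c$ into $L$ groups of size at least $cn/(2L)$. For a subspace $E$ of dimension at most $L$ we have $\sum_j\|P_E\rho_j\|^2\le Ln^{1-\delta}$. Hence at least half of the indices in any group satisfy ${\rm dist}(\rho_j,E)^2\ge c/2$.

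Expose the marks one group at a time. With probability at least $1-L\exp(-c_2\log^2n)$, we find marked indices $j_1,\dots,j_L$ such that each $\rho_{j_l}$ is at distance at least $\sqrt{c/2}$ from the span of the earlier ones. Now condition on everything except the $L$ coins at these indices. The $2^L$ possible values of $\sum_j\bar X_j\rho_j$ are $r\sqrt{c/2}$-separated, as one sees from the last coin at which two outcomes differ. So at most one of them has squared norm below $cr^2/8$. Since $cr^2/8\ge4/\Lambda$, the lemma follows.
\end{proof}

Fix $z$ and $\eta\in[n^{-1+\delta},1]$, and define
$$\Event(\eta,c):=\bigl\{\av{a^\flat},\av{b^\flat}\ge c\ \mbox{ and }\ y_a,y_b\le1/c\bigr\}.$$
On this event $y_a,y_b\ge c^{1/\beta}$. Call a matrix {\it spread} if $\av{a^\flat},\av{b^\flat}\ge c/2$. By (G3), on $\Event(\eta,c)$ the matrix $H$ stays spread after we delete at most $2\sqrt{n\eta}$ indices and alter one row. The matrices $R$ and $\widetilde R$ of a spread matrix satisfy the hypotheses of Lemma~\ref{ball}. Applying that lemma conditionally on the minor in (G4), we get
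\begin{equation}\label{pq}
\mbox{on $\Event(\eta,c)$, w.o.p., $\ p,q\ge4/\Lambda\ $ at every index.}
\end{equation}
This holds for $H$, for any given principal minor missing at most $\sqrt{n\eta}$ indices, and for $H$ with one prescribed entry. If a row is replaced with zero, the bound on $q$ still holds.

Let $h$ be one of the seven functions $a,b,a^\flat,b^\flat,a^\beta,b^\beta,T$ of a block, and write $h(p,q,\zeta)$ for its value at \eqref{schur}. Take a smooth $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,1/2]$ and $1$ on $[1,\infty)$, and set
$$f_h(p,q,\zeta):=\chi(\Lambda p)\chi(\Lambda q)\,h(p,q,\zeta).$$
A derivative of $h$ in $p$, $q$ or $\zeta$ costs a factor $O(1/p)$, $O(1/q)$ or $O((pq)^{-1/2})$, respectively. Thus $f_h$ and its derivatives of bounded order are $O(\Lambda^C)$ on $\R^2\times\C$.

\begin{lemma}\label{selfc}
Let $t_0,\gamma$ be as in Lemma~\ref{adm}(ii), and put $\eta':=\eta-t_0m$. On $\Event(\eta,c)$, w.o.p.,
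\begin{equation}\label{sce}
\av h=\E_{S,S'}f_h(\eta'+y_bS,\;\eta'+y_aS',\;z)+O\bigl(\Lambda^C(n^{-\gamma}+(n\eta)^{-c_\alpha})\bigr),
\end{equation}
where $c_\alpha>0$ depends only on $\alpha$. When $\eta'\ge0$, one may replace $f_h$ with $h$.
\end{lemma}
\begin{proof}
Relabel the indices by an independent uniform permutation. This changes neither the law of $H$ nor the quantities in \eqref{sce}. Let $H^{(k)}$ be the minor without the indices $1,\dots,k$, and put $L:=\lfloor\sqrt{n\eta}\rfloor$. Let $V_k$ be the value of $h$ at the block with index $k$ of $H^{(k-1)}$, projected onto the disc of radius $\Lambda$. We evaluate $V:=L^{-1}\sum_{k\le L}V_k$ by two martingales.

First, condition on the matrix before relabelling, and reveal the labels $1,2,\dots$ in turn. The conditional mean of $V_k$ is the average of the projected function over all blocks of $H^{(k-1)}$. By (G3), Jensen's inequality and \eqref{pq}, it equals $\av h+O(\Lambda(L/n\eta)^\beta)$. By Azuma's inequality, w.o.p.,
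\begin{equation}\label{first}
V=\av h+O\bigl(\Lambda(L/n\eta)^\beta+\Lambda L^{-1/2}\log n\bigr).
\end{equation}

Second, reveal the minors in the order $H^{(L)},H^{(L-1)},\dots,H^{(0)}$. By Azuma's inequality again, w.o.p.\ $V$ is within $\Lambda L^{-1/2}\log n$ of the average of the $\E[V_k\,|\,H^{(k)}]$. By \eqref{pq}, it is enough to compute this expectation when $H^{(k)}$ is spread and its blocks satisfy $a_j',b_j'\le\Lambda$. By Lemma~\ref{ball}, we then have $V_k=f_h(p,q,\zeta)$ with overwhelming conditional probability.

Put $M:=(n\eta)^{1/10}$ and replace by zero all coordinates of $X$ and $Y$ of modulus greater than $M$. This changes the two vectors with probability $O(M^{-\alpha})$. The truncated coordinates have second moment $O(M^2/n)$ and mean $O(M(\log n)/n)$. Let $Q$ be $T'$, or the off-diagonal part of $R'$ or $\widetilde R'$. Split each coordinate into its mean and its centered part. By (G1), the form with matrix $Q$ in (G4) then has second moment at most
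$$CM^4(\log n)^4\,\frac{\|Q\|_{HS}^2+\|Q\|^2}{n^2}\le\frac{\Lambda^CM^4}{n\eta}.$$
Also $\E\min(1,|A_{kk}|)\le Cn^{-1/2}$. Hence, with an error $O(\Lambda^C(n\eta)^{-\alpha/10})$,
$$\E[V_k\,|\,H^{(k)}]=\E_{X,Y}f_h\Bigl(\eta+\sum_jb_j'|X_j|^2,\ \eta+\sum_ja_j'|Y_j|^2,\ z\Bigr).$$
Write the first argument as $\eta-t_0m'+\sum_jb_j'(|X_j|^2+t_0/n)$, and the second one likewise. Using \eqref{stable}, replace the brackets one at a time with independent copies of $n^{-1/\beta}S$. The total error is $O(\Lambda^Cn^{-\gamma})$. By stability, the new sums are distributed as $y_b'S$ and $y_a'S'$.

By (G3), $m',y_a',y_b'$ differ from $m,y_a,y_b$ by $O(\Lambda(L/n\eta)^\beta)$. Since $\E\min(1,sS)\le Cs^\beta$, removing the primes costs $O(\Lambda^C(L/n\eta)^{\beta^2})$. Comparison with \eqref{first} proves \eqref{sce}. The last assertion follows from the lower tail bound for $S$, since $\Lambda^\beta\ge\log^4n$.
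\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
Take $t_0=0$. We claim that there is $c_*=c_*(\alpha,r_0)>0$ with the following property: for every fixed $c>0$ and large $n$, the event $\Event(\eta,c)$ and the relations \eqref{sce} together imply $\Event(\eta,c_*)$. By compactness and dominated convergence, it suffices to bound the solutions of the exact relations
$$\av h=\E\,h(\eta+y_bS,\ \eta+y_aS',\ z),\qquad \av a=\av b,$$
with $\eta\in[0,1]$, $|z|\le r_0$ and $y_a,y_b\in(0,\infty)$.

The function
$$J(u,v):=\E\frac{\eta+uS}{(\eta+uS)(\eta+vS')+|z|^2}$$
is non-decreasing in $u$ and strictly decreasing in $v$. The relation $\av a=\av b$ reads $J(y_a,y_b)=J(y_b,y_a)$, so $y_a=y_b=:y$. The relation for $h=b^\beta$ gives
$$y^{2\beta}\le\E S^{-\beta}\qquad\mbox{and}\qquad 1\ge\E\Bigl(\frac S{yS(1+yS')+r_0^2}\Bigr)^\beta.$$
The last expectation tends to infinity as $y\to0$, because $\E S^\beta=\infty$. This is the reason why no value of $z$ is exceptional. So $y$ is bounded above and below in terms of $\alpha$ and $r_0$. The relations for $a^\flat$ and $b^\flat$ then bound $\av{a^\flat}$ and $\av{b^\flat}$ from below. The claim is proved.

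At $\eta=1$ we have $(1+\|H_i\|^2)^{-1}\le a_i\le1$, where $H_i$ is the $i$-th row. The rows are independent, and $\P\{\|H_i\|\le C\}\ge1/2$. The same applies to the columns. Hence $\Event(1,c)$ holds w.o.p.\ for some $c$. By (G2), $\Event(\eta,c_*)\subset\Event(\eta/2,c_*/2)$. Induction gives $\Event(\eta,c_*)$ w.o.p.\ for all $\eta=2^{-j}\ge n^{-1+\delta}$.

The bounds on the individual $a_i,b_i$, for $H$ and for the altered matrices, now follow from \eqref{pq} and the remark after it. We pass to all $\eta$ by (G2), and to all $z$ by a net of mesh $n^{-3}$, since $G$ is $\eta^{-2}$-Lipschitz in $z$.
\end{proof}

We next identify the density of eigenvalues. For a fixed matrix $H$, consider
$$F(\lambda):=\sup_{\eta>0}\Bigl\{\log\det\bigl((H-\lambda)^*(H-\lambda)+\eta^2\bigr)-n\eta^2/t\Bigr\}.$$
The expression in braces is strictly concave in $\eta^2$, and its critical point equation is $\eta=tm$. Suppose that at $\lambda=0$ this equation has a positive solution, and denote it by $\eta_t(H)$. Then $F$ is smooth near $0$ and $\partial F=-\tr T$, with $T$ evaluated at $H-\lambda$ and $\eta_t(H-\lambda)$. We set
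$$\sigma_t(H):=n^{-1}\dd F(0).$$

\begin{prop}\label{density}
Let $\hat A$ have i.i.d.\ entries distributed as $\hat x$, and let $z\in\C$. If $\nu=\nu(\alpha,\kappa)$ is small enough, then w.o.p.\ $\eta_t(\hat A-z)$ exists, is at least $n^{-1/100}$, and
$$|\sigma_t(\hat A-z)-\sigma(z)|\le n^{-c}.$$
\end{prop}
\begin{proof}
Apply Lemma~\ref{selfc} with $t_0=t$ and $\gamma=\gamma_0$. Both sides of \eqref{sce} are H\"older continuous in $(z,\eta)$, with constants polynomial in $n$. So, w.o.p., \eqref{sce} holds for all $|z'-z|\le1$ and $\eta\in[n^{-1/2},1]$ at once. The error is at most $n^{-2\gamma_1}$, where $\gamma_1>0$ depends only on $\alpha$ and $\kappa$.

Since $c\le m\le\Lambda$, the solution $\eta(z'):=\eta_t(\hat A-z')$ exists and lies in $[ct,\Lambda t]$. In particular, it is at least $n^{-1/100}$. At this point $\eta'=0$. The relation for $b^\beta$ becomes $\Theta(y_ay_b,|z'|^2)=1+O(n^{-2\gamma_1})$, whence $y_ay_b=\vartheta(|z'|^2)+O(n^{-2\gamma_1})$. The relation for $T$ then gives
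\begin{equation}\label{cauchy}
-\av T\bigl(z',\eta(z')\bigr)=\overline{z'}\;\E\bigl(|z'|^2+\vartheta(|z'|^2)SS'\bigr)^{-1}+O(n^{-2\gamma_1}).
\end{equation}
At $z'=z$, the $\bar\partial$-derivative of the left side is $\sigma_t(\hat A-z)$, and that of the main term on the right is $\sigma(z)$.

It remains to differentiate the error. The partial derivatives of $m/\eta$ and $\av T$ in $(z',\eta)$ of order at most two are $O(\eta^{-4})$. At $\eta=\eta(z')$, the Cauchy--Schwarz inequality gives
$$|\partial_\eta(m/\eta)|=\frac{2\eta}n\tr(H^*H+\eta^2)^{-2}\ge\frac{2\eta}{t^2}\ge1.$$
By implicit differentiation, the second derivatives of the left side of \eqref{cauchy} are $O(t^{-16})$. A finite difference with step $n^{-\gamma_1}$ now yields $|\sigma_t(\hat A-z)-\sigma(z)|\le Cn^{-\gamma_1}t^{-16}$. It suffices to take $\nu<\gamma_1/100$.
\end{proof}

From now on $\nu$ is fixed in this way.

\section{Coverings by cubes, and the smallest singular value}\label{cover}

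We prove the first part of Theorem~B for both laws that we need.

\begin{prop}\label{smin}
Let $A$ have i.i.d.\ entries distributed as $x$ or as $\tilde x$, and let $r_0,\delta,B>0$. Then for large $n$,
$$\P\{s_n(A-z)\le u/n\}\le n^\delta u^2+n^{-B}\qquad\mbox{for all }u>0,\ |z|\le r_0.$$
\end{prop}

Let $H_1,\dots,H_n$ be the rows of $H=A-z$. A {\it cube} means an axis-parallel cube in $\C^n=\R^{2n}$. The next lemma is our version of the construction in \cite[Sections~2 and~3]{RT}.

\begin{lemma}\label{contr}
There is a non-random family $\mathcal D$ of at most $e^{Cn}$ diagonal matrices $D={\rm diag}(d_i)$, with $d_i\in(0,1]$ and $\det D\ge e^{-Cn}$, which has the following property. With probability at least $1-e^{-n}$ there is $D\in\mathcal D$ such that
$$|H_i(w-w')|\le\sqrt{2n}\,h/d_i,\qquad i\le n,$$
for every $h>0$ and any two points $w,w'$ in a cube of side $h$.
\end{lemma}
\begin{proof}
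Let $k_i$ be the least non-negative integer with $\|H_i\|\le2^{k_i}$. Truncating the entries at $r$ and using Lemma~\ref{adm}(i), we get $\P\{\|H_i\|>r\}\le Cr^{-\alpha}$. So $\E2^{\beta k_i}\le C$. By independence and Markov's inequality, $\sum_ik_i\le C_1n$ with probability at least $1-e^{-n}$. Let $\mathcal D$ consist of all matrices ${\rm diag}(2^{-k_i})$ with integers $k_i\ge0$ and $\sum_ik_i\le C_1n$. There are at most $2^{(C_1+1)n}$ of them. It remains to note that a cube of side $h$ has diameter $\sqrt{2n}\,h$.
\end{proof}

Let $\xi'$ be an independent copy of $\xi$, and define
$$\Psi(u):=1-|\E e^{i\re(u\xi)}|^2=\tfrac12\,\E\bigl|e^{i\re(u(\xi-\xi'))}-1\bigr|^2,\qquad u\in\C.$$
The function $\sqrt\Psi$ is even and subadditive. There is $c_0>0$ such that
\begin{equation}\label{psi}
\Psi(u)\ge c|u|^\alpha\qquad\mbox{for }|u|\le c_0.
\end{equation}
Indeed, the limiting angular measure is not carried by a line. So for some $c'>0$ and all small $u$, the event $\{c'\le|\re(u\xi)|\le2,\ |u\xi'|\le c'/2\}$ has probability at least $c|u|^\alpha$.

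Let $L:=n^{\delta'}$, where $\delta'>0$ is a small constant. Call $v\in\C^n$ {\it flat} if $\|v\|=\sqrt n$ and $\|v\|_\infty\le L$. For a flat vector, set
$$\LCD(v):=\min\Bigl\{|\theta|:\ \theta\in\C,\ |\theta|\ge c_0/L,\ \sum_j\Psi(\theta v_j)\le L\Bigr\},$$
with $\min\emptyset=\infty$. This is a variant of the least common denominator of \cite{RV}, close to the randomized one of \cite{LTV}.

\begin{lemma}\label{esseen}
Let $v$ be flat and let $x_j$ be independent copies of $x$. For $u\ge n^{-1/\alpha}/\LCD(v)$,
$$\sup_{\lambda\in\C}\P\Bigl\{\Bigl|\sum_jx_jv_j-\lambda\Bigr|\le u\Bigr\}\le CL^{4/\alpha}u^2+Ce^{-L/2}.$$
For copies of $\tilde x$ the same bound holds for all $u>0$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the characteristic function of $n^{1/\alpha}\sum_jx_jv_j$, and put $\rho:=n^{1/\alpha}u$. By Esseen's inequality \cite{Esseen}, the probability is at most $C\rho^2\int_{|\theta|\le1/\rho}|\varphi(\theta)|\,d^2\theta$. We have $|\varphi(\theta)|\le\exp(-\frac12\sum_j\Psi(\theta v_j))$.

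Flatness gives $\sum_j|v_j|^\alpha\ge n/L^2$. So by \eqref{psi} the integral over $|\theta|\le c_0/L$ is at most $C(L^2/n)^{2/\alpha}$. For $c_0/L\le|\theta|<\LCD(v)$ the integrand is at most $e^{-L/2}$. This proves the first claim.

The law of $\hat x$ dominates half of the law of $x$. So for $\tilde x$ the estimate over $|\theta|\le c_0/L$ holds with $\Psi/4$ in place of $\Psi$. The rest of the plane is controlled by the Gaussian factor $\exp(-tn^{2/\alpha}|\theta|^2/4)$.
\end{proof}

\begin{lemma}\label{normal}
Let the entries be distributed as $x$, let $\delta'$ be small enough in terms of $\alpha$, and let $B>0$. W.o.p., no flat vector $v$ with $\LCD(v)\le n^B$ satisfies $H_1v=\dots=H_{n-1}v=0$.
\end{lemma}
\begin{proof}
Fix $\ell\in[c_0/L,n^B]$. Let $\mathcal S_\ell$ be the set of vectors $\theta v$ such that $v$ is flat, $|\theta|=\LCD(v)\in[\ell,2\ell]$, and $\sum_j\Psi(\theta v_j)\le L$. It is enough to exclude null vectors in $\mathcal S_\ell$ for $O(\log n)$ values of $\ell$.

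We first cover $\mathcal S_\ell$ by cubes. Tile $\C$ by closed squares of diameter $c_0$, and choose a minimizer of $\Psi$ in each square. For $w\in\mathcal S_\ell$, let $p_j$ be the chosen point of a square containing $w_j$. As $\|w\|_\infty\le2L\ell$, there are at most $(CL\ell)^{2n}$ possible vectors $p$. By subadditivity, $\Psi(w_j-p_j)\le4\Psi(w_j)$. So \eqref{psi} gives
$$\sum_j|w_j-p_j|^\alpha\le CL=Cnh^\alpha,\qquad\mbox{where }h:=(L/n)^{1/\alpha}.$$
The number of $k\in\Z[i]^n$ with $\sum_j|k_j|^\alpha\le Cn$ is at most $e^{Cn}(\sum_{k\in\Z[i]}e^{-|k|^\alpha})^n$. Hence $\mathcal S_\ell$ is covered by $(CL\ell)^{2n}$ cubes of side $h$. In each cube that meets $\mathcal S_\ell$, choose a non-random anchor point from $\mathcal S_\ell$.

Put $\rho:=\sqrt{2n}\,h$. Suppose the event of Lemma~\ref{contr} holds and $\mathcal S_\ell$ contains a null vector. Then some anchor $w'=\theta v$ and some $D\in\mathcal D$ satisfy $|H_iw'|\le\rho/d_i$ for all $i<n$.

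Fix $w'$ and $D$. Since $\rho\ge n^{-1/\alpha}$, Lemma~\ref{esseen} applies with $u=\rho/(d_i|\theta|)$. The term $e^{-L/2}$ is negligible because $\ell\le n^B$. By independence of the rows, the probability of the last event is at most
$$(\det D)^{-2}\bigl(CL^{2/\alpha}\rho/\ell\bigr)^{2(n-1)}.$$
Summing over the anchors and over $\mathcal D$, we get at most
$$(L\ell)^2\bigl(CL^{1+2/\alpha}\rho\bigr)^{2(n-1)}\le(L\ell)^2\bigl(CL^{1+3/\alpha}n^{1/2-1/\alpha}\bigr)^{2(n-1)}.$$
As $\alpha<2$, this is less than $e^{-n}$ when $\delta'$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{smin}]
We may assume that $B$ is large and $n^{-B}\le u\le1$. Put $\eta:=n^{-1+\delta'}$. For each $i$ choose $v^i$, depending only on the rows other than $H_i$, which is annihilated by these rows and has norm $\sqrt n$.

A unit null vector $v$ of a square matrix satisfies $R\ge vv^*/\eta$, and therefore
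\begin{equation}\label{null}
|v_j|^2\le\eta b_j\qquad\mbox{for all }j.
\end{equation}
Apply this to $H$ with the $i$-th row replaced with zero. By Proposition~\ref{local}, $v^i$ is flat w.o.p. Lemmas~\ref{esseen} and~\ref{normal} give, for any $B'$,
$$\P\{|H_iv^i|\le2u\}\le CL^{4/\alpha}u^2+O(n^{-B'}).$$

Suppose $s_n(H)\le u/n$, and let $y$ be a corresponding unit left singular vector. Then $\widetilde R\ge yy^*/(2\eta)$, so w.o.p.\ $\|y\|_\infty\le L/\sqrt n$. Hence at least $n/(2L^2)$ indices satisfy $|y_i|^2\ge1/(2n)$. For each of them,
$$|H_iv^i|=|y^*Hv^i|/|y_i|\le2u.$$
By Markov's inequality, this has probability at most $CL^{2+4/\alpha}u^2+O(L^2n^{-B'})$. It remains to take $\delta'$ small and $B'$ large.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The first part is contained in Proposition~\ref{smin}. For the second, apply \eqref{null} to $A-\lambda$, where $\lambda$ is the eigenvalue and $\eta=n^{-1+\delta}$. Proposition~\ref{local} holds for all $|z|\le r_0$ at once, so $|v_j|^2\le n^{-1+\delta}\Lambda$.
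\end{proof}

\section{Local statistics --- Gaussian perturbations of a fixed matrix}\label{gauss}

Put $N:=n/t$, and let $W$ denote a square matrix of i.i.d.\ standard complex Gaussians. The method of this section is that of Maltsev and Osman \cite{MO}; see also \cite{Osman}. Their theorems assume multi-resolvent bounds which we do not have, so we give a complete proof in our regime.

\begin{prop}\label{gdiv}
Let $H$ be a non-random $n\times n$ matrix with $\eta:=\eta_t(H)\ge n^{-1/100}$ and $\sigma:=\sigma_t(H)\ge c$. Let $\rho_k$ be the $k$-point correlation function of the eigenvalues of $H+W/\sqrt N$. Then, with $\lambda_j:=w_j/\sqrt{n\sigma}$,
$$(n\sigma)^{-k}\rho_k(\lambda_1,\dots,\lambda_k)=\det\bigl(\mathcal K(w_i,w_j)\bigr)+o(1),$$
uniformly in $H$ and in bounded $w_1,\dots,w_k$.
\end{prop}

We start with three exact formulas. For a unit vector $v$, let $H_v$ be the compression of $H$ to $v^\perp$. Let $dv$ be the invariant measure of total mass $\pi^{n'-1}/(n'-1)!$ on the projective space of $\C^{n'}$. For a matrix $H'$ of size $n'$, define
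\begin{align*}
Z(H',\lambda)&:=(N/\pi)^{n'}\int e^{-N\|(H'-\lambda)v\|^2}dv,\\
\mathcal P(H')&:=\E\prod_{j\le k}\bigl|\det(H'+W/\sqrt N-\lambda_j)\bigr|^2.
\end{align*}
Let $\mu_{H',\lambda}$ be the probability measure proportional to the integrand in $Z(H',\lambda)$. Put $H^0:=H$ and $H^j:=(H^{j-1})_{v_j}$, where $v_j$ is drawn from $\mu_{H^{j-1},\lambda_j}$. With $\Delta$ the Vandermonde determinant, the partial Schur decomposition \cite{MO} gives
\begin{equation}\label{kr}
\rho_k(\lambda_1,\dots,\lambda_k)=|\Delta(\lambda)|^2\;\E\Bigl[\mathcal P(H^k)\prod_{j\le k}Z(H^{j-1},\lambda_j)\Bigr].
\end{equation}
To see this, apply the Kac--Rice formula to $(\lambda,v)\mapsto(M-\lambda)v$, where $M=H+W/\sqrt N$. The Jacobian at a zero is $|\det(M_v-\lambda)|^2$. The matrix $M_v$ is independent of the Gaussian vector $Mv$, and at a zero it carries the other eigenvalues. Repeating this $k$ times gives \eqref{kr}.

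Next, let $\Xi:={\rm diag}(\lambda_j)$ and $\mathbf H:=I_k\otimes H'-\Xi\otimes I$. The duality formula for characteristic polynomials (see \cite{Grela,MO}) reads
\begin{equation}\label{dual}
\mathcal P(H')=(N/\pi)^{k^2}\int_{\C^{k\times k}}e^{-N\tr QQ^*}\det\begin{pmatrix}Q\otimes I&\mathbf H\\-\mathbf H^*&Q^*\otimes I\end{pmatrix}dQ.
\end{equation}
Finally, let $\Omega:={\rm diag}(w_j)$ and let $dU$ be the Haar probability measure on $U(k)$. The Harish-Chandra--Itzykson--Zuber formula \cite{IZ} is
\begin{equation}\label{hciz}
\int e^{\tr(U^*\Omega U\Omega^*)}dU=\Bigl(\prod_{j<k}j!\Bigr)\frac{\det(e^{w_i\bar w_j})}{|\Delta(w)|^2}.
\end{equation}

From now on $H'$ is any compression of $H$ of codimension at most $k$, and all estimates are uniform in $H'$. Put
$$d(H'):=\det(H'^*H'+\eta^2),\qquad \tau:=\tr(H^*H+\eta^2)^{-2}.$$
The equation for $\eta$ says that $\tr(H^*H+\eta^2)^{-1}=N$. Hence
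$$\eta^2\le t\le1,\qquad n\le N^2/n\le\tau\le n\eta^{-4}.$$
Consider the following function, which is holomorphic near the origin of $\C^3$:
$$\Phi(u_0,u_1,u_2):=\log\det\begin{pmatrix}\eta+u_0&H-u_1\\-H^*+u_2&\eta+u_0\end{pmatrix}-N(\eta+u_0)^2.$$
Its derivatives at the origin satisfy
$$\Phi_0=0,\qquad \Phi_{00}=-4\eta^2\tau,\qquad \Phi_{01}=\overline{\Phi_{02}}=2\tr RT,\qquad \Phi_{12}=\tr R\widetilde R\ge0.$$
Maximizing over $u_0$, we find that the second-order Taylor polynomial of $F(\lambda)-F(0)$ is
\begin{equation}\label{q}
\mathfrak q(\lambda):=2\re(\Phi_1\lambda)+\re(\Phi_{11}\lambda^2)+\Phi_{12}|\lambda|^2+\frac{2(\re(\Phi_{01}\lambda))^2}{|\Phi_{00}|}.
\end{equation}
In particular,
\begin{equation}\label{sig}
n\sigma=\Phi_{12}+\frac{|\Phi_{01}|^2}{|\Phi_{00}|}=\tr R\widetilde R+\frac{|\tr RT|^2}{\eta^2\tau}.
\end{equation}

Let $U_0,U_1,U_2$ be $k\times k$ matrices of norm at most $s\le\eta/4$. With tensor products omitted, expansion of the logarithm gives
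\begin{multline}\label{taylor}
\log\det\begin{pmatrix}\eta+U_0&H'-U_1\\-H'^*+U_2&\eta+U_0\end{pmatrix}-N\tr(\eta+U_0)^2
=k\bigl(\log d(H')-N\eta^2\bigr)\\
+\sum_a\Phi_a\tr U_a+\frac12\sum_{a,b}\Phi_{ab}\tr U_aU_b+O(\eta^{-2}s+n\eta^{-3}s^3).
\end{multline}
Here we have replaced the derivatives for $H'$ with those for $H$. They are traces involving one or two resolvents, so the rank argument of (G3) shows that they differ by $O(\eta^{-2})$.

\begin{lemma}\label{boson}
Let $|\lambda|\le C/\sqrt{n\sigma}$. Then
$$Z(H',\lambda)=(1+o(1))\frac N{\pi\sqrt{2\pi\tau}}\;\frac{e^{N\eta^2-\mathfrak q(\lambda)}}{d(H')}.$$
The ratio $d(H'_v)/d(H')$ never exceeds $\eta^{-2}$. It equals $(1+o(1))\,n\sigma\tau/N^2$ with overwhelming $\mu_{H',\lambda}$-probability.
\end{lemma}
\begin{proof}
Put $Y:=((H'-\lambda)^*(H'-\lambda)+\eta^2)^{-1}$, and let $\omega$ be a centered complex Gaussian vector with covariance $Y/N$. The pair $(\|\omega\|^2,\omega/\|\omega\|)$ has density
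\begin{equation}\label{joint}
\pi(N/\pi)^{n'}(\det Y)^{-1}s^{n'-1}\exp\bigl(-Ns(\|(H'-\lambda)v\|^2+\eta^2)\bigr)
\end{equation}
with respect to $ds\,dv$. Therefore $Z(H',\lambda)=\pi^{-1}e^{N\eta^2}(\det Y)f(1)$, where $f$ is the density of $\|\omega\|^2$.

The variable $N\|\omega\|^2$ is a weighted sum of independent exponential variables. Its mean and variance are
$$\tr Y=N+\eta^{-1}\re(\Phi_{01}\lambda)+O(\eta^{-4}),\qquad \tr Y^2=(1+o(1))\tau.$$
The weights are at most $\eta^{-2}=o(\sqrt\tau)$. So the characteristic function of the standardized sum tends to the Gaussian one, and its modulus at $\theta$ is at most $(1+\theta^2/2)^{-1}$. Hence the densities converge uniformly. By \eqref{sig}, the point $N$ is within a bounded number of standard deviations of the mean. Thus
$$f(1)=(1+o(1))\frac N{\sqrt{2\pi\tau}}\exp\Bigl(-\frac{2(\re(\Phi_{01}\lambda))^2}{|\Phi_{00}|}\Bigr).$$
We compute $\det Y$ from the scalar case of \eqref{taylor}. Together with \eqref{q}, this gives the first claim.

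Let $R',\widetilde R',T'$ be attached to $H'$. Jacobi's identity for complementary minors gives
$$d(H'_v)/d(H')=(v^*R'v)(v^*\widetilde R'v)+|v^*T'v|^2.$$
This is the determinant of a $2\times2$ compression of the resolvent, so it is at most $\eta^{-2}$.

Let $\|E\|\le1/\eta$. Then $\|Y^{1/2}EY^{1/2}\|_{HS}/N\le\eta^{-3}n^{-1/2}$. By the Gaussian Hanson--Wright inequality, $\omega^*E\omega=N^{-1}\tr EY+O(n^{-1/3})$ w.o.p. Apply this with $E=I,R',\widetilde R',T'$, and then replace $\lambda$ with $0$ and $H'$ with $H$ in the traces. For $v=\omega/\|\omega\|$ we obtain, w.o.p.,
$$\frac{d(H'_v)}{d(H')}=\frac{\tau\tr R\widetilde R+\eta^{-2}|\tr RT|^2}{N^2}+O(n^{-1/4})=\frac{n\sigma\tau}{N^2}+O(n^{-1/4}).$$
The main term is at least $\sigma\ge c$.

Finally, for $s\in[1-1/n,1]$ the density \eqref{joint} is at least $e^{-1}$ times its value at $s=1$. As $f(1)\ge c$, the measure $\mu_{H',\lambda}$ is at most $Cn$ times the law of $\omega/\|\omega\|$. So the estimate also holds w.o.p.\ under $\mu_{H',\lambda}$.
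\end{proof}

\begin{lemma}\label{fermion}
We have
$$\mathcal P(H')=(2\pi)^{k/2}\Bigl(\frac{N^2}\tau\Bigr)^{k^2/2}\prod_{j\le k}\Bigl(d(H')\,e^{\mathfrak q(\lambda_j)-N\eta^2}\Bigr)\cdot\Bigl(\frac{\pi^k\det(\mathcal K(w_i,w_j))}{|\Delta(w)|^2}+o(1)\Bigr).$$
\end{lemma}
\begin{proof}
In \eqref{dual} write $Q=UP$, where $U$ is unitary and $P=\eta+U_0$ is positive definite with eigenvalues $p_j$. Then
$$dQ=\frac{(2\pi)^{k(k+1)/2}}{\prod_{j<k}j!}\prod_jp_j\prod_{i<j}\Bigl(\frac{p_i+p_j}2\Bigr)^2\,dU\,dU_0,$$
where $dU_0$ is the Lebesgue measure on Hermitian matrices with the Hilbert--Schmidt norm. Multiply the first block row in \eqref{dual} by $U^*$ and the second block column by $U$. The integrand becomes the exponential of the left side of \eqref{taylor}, with $U_1=U^*\Xi U$ and $U_2=\Xi^*$. We split the integral into three regions, using $s_0:=n^{-2/5}$ and $s_1:=n^{-1/15}$.

\smallskip
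{\it 1) $\|U_0\|\le s_0$.} The error in \eqref{taylor} is $o(1)$, and the products over the $p_j$ in $dQ$ give $(1+o(1))\eta^{k^2}$. The terms that involve $U_0$ are
$$\tfrac12\Phi_{00}\tr U_0^2+\tr U_0E,\qquad E:=\Phi_{01}U_1+\Phi_{02}U_2.$$
By \eqref{sig}, $\|E\|^2\le C|\Phi_{00}|$ and $\Phi_{12}\tr U_1U_2=O(1)$. All other terms are independent of $U$ and $U_0$. So the relative error $o(1)$ in the integrand gives an additive error $o(1)$ in the last bracket of the lemma.

Since $|\Phi_{00}|s_0^2\ge n^{1/6}$, we may extend the Gaussian integral to all $U_0$. It equals
$$(2\pi/|\Phi_{00}|)^{k^2/2}\exp\bigl(\tr E^2/(2|\Phi_{00}|)\bigr).$$
The total exponent is then
$$k\bigl(\log d(H')-N\eta^2\bigr)+\sum_j\bigl(\mathfrak q(\lambda_j)-|w_j|^2\bigr)+\tr(U^*\Omega U\Omega^*).$$
Integrating over $U$ by \eqref{hciz}, we get the stated expression.

\smallskip
{\it 2) $s_0<\|U_0\|\le s_1$.} Since $|\Phi_{00}|\ge4n\eta^2$ and $s_1=o(\eta^5)$, the error in \eqref{taylor} is $o(|\Phi_{00}|\|U_0\|^2)$. So this region contributes $O(\exp(-cn^{1/6}))$ to the last bracket.

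\smallskip
{\it 3) $\|U_0\|>s_1$.} Take $\rho=Cn^{-1/2}\ge\|\Xi\|$. For $\Xi=0$, the singular values of the block matrix are $(s_i(H')^2+p_j^2)^{1/2}$, each taken twice. Restoring $\Xi$ moves each of them by at most $\rho$. As $(s+\rho)^2\le(s^2+\rho)(1+\rho)$, the modulus of the integrand is at most
$$\exp\Bigl(O(n^{3/5})+\sum_j\phi(p_j^2+\rho)\Bigr),\qquad \phi(v):=\log\det(H'^*H'+v)-Nv.$$
The function $\phi$ is concave, $|\phi'(\eta^2)|\le C\eta^{-2}$, and $\phi''\le-n/8$ on $(0,2\eta^2]$. Hence $\phi\le\phi(\eta^2)+1$ everywhere, and
$$\phi(v)\le\phi(\eta^2)-cn\eta s_1|v-\eta^2|\qquad\mbox{if }|v-\eta^2|\ge\eta s_1/2.$$
The last condition holds for $v=p_j^2+\rho$ whenever $|p_j-\eta|>s_1$. So the integral over this region is at most $\exp(k\phi(\eta^2)-n^{4/5})$. This is negligible, because $\mathfrak q(\lambda_j)=O(n^{3/5})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gdiv}]
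Insert the two lemmas into \eqref{kr}. The factors $e^{\mathfrak q(\lambda_j)-N\eta^2}$ cancel, and we get
$$\rho_k=(n\sigma)^{-k(k-1)/2}\Bigl(\frac{N^2}\tau\Bigr)^{k(k+1)/2}\,\E\prod_{j\le k}\frac{d(H^k)}{d(H^{j-1})}\cdot\Bigl(\det\bigl(\mathcal K(w_i,w_j)\bigr)+o(1)\Bigr).$$
By the second part of Lemma~\ref{boson}, the expectation is $(1+o(1))(n\sigma\tau/N^2)^{k(k+1)/2}$.
\end{proof}

\section{Local statistics --- proof of Theorem~A}\label{final}

For $\theta\in[0,1]$, let $A^\theta$ have i.i.d.\ entries which are distributed as $\tilde x$ with probability $\theta$, and as $x$ otherwise. Thus $A^0=A$, while $A^1$ has the law of $\hat A+W/\sqrt N$. Fix $z\in\C$ and put
$$\delta:=\nu/100,\qquad \eta_*:=n^{-1-\delta},\qquad H_w:=A^\theta-z-w/\sqrt n.$$
For a real $f\in C_c^\infty(\C)$, Girko's formula gives
$$\mathcal L_f:=\sum_if\bigl(\sqrt n(\lambda_i-z)\bigr)=\frac1\pi\int\dd f(w)\log\det(H_w^*H_w)\,d^2w.$$
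Let $\mathcal L_f^*$ be the same integral with $H_w^*H_w+\eta_*^2$ in place of $H_w^*H_w$. As in \cite{TV,CES}, we first regularize and then exchange the entries. The first step is where Section~\ref{cover} is used.

\begin{lemma}\label{reg}
For $\theta\in\{0,1\}$ and every integer $p\ge1$, we have $\E|\mathcal L_f-\mathcal L_f^*|^p\to0$.
\end{lemma}
\begin{proof}
Let $\psi(w):=\sum_j\log(1+\eta_*^2/s_j(H_w)^2)$. We need to show that $\E\int\psi^p\to0$, where the integral is over the support of $f$. Express $\det H_w$ through the eigenvalues. Since all powers of the logarithm are locally integrable, we get the crude bound $\E\int\psi^{2p}\le n^{C}$. So for each $w$ we may discard an event of probability $O(n^{-B})$, with $B$ large.

Let $\delta'>0$ be small and $\eta:=n^{-1+\delta'}$. By Proposition~\ref{local}, w.o.p.\ $\sum_j\eta^2/(s_j^2+\eta^2)=n\eta m\le n^{\delta'}\Lambda$. Treating the cases $s_j\ge\eta$ and $s_j<\eta$ separately, we obtain
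$$\psi(w)\le2n^{\delta'}\Lambda\bigl(n^{-2\delta}+\log(1+\eta_*^2/s_n^2)\bigr).$$
By Proposition~\ref{smin}, the logarithm is $O(\log n)$ outside an event of probability $O(n^{-B})$. It is at most $n^{-\delta}$ outside an event of probability $2n^{\delta'-\delta}$. Thus $\E\int\psi^p\le n^{(2p+1)\delta'-\delta}+o(1)$, which tends to zero for small $\delta'$.
\end{proof}

Fix $f_1,\dots,f_p$, and put $\mathcal M:=1+\sum_l(\mathcal L_{f_l}^*)^{2p}$. We write $\E_\theta$ for the expectation with respect to $A^\theta$.

\begin{lemma}\label{swap}
Let $P$ be a fixed polynomial of degree at most $2p$ in $\mathcal L_{f_1}^*,\dots,\mathcal L_{f_p}^*$. Then
$$\Bigl|\frac d{d\theta}\E_\theta P\Bigr|\le n^{-\nu/2}\,\E_\theta\mathcal M.$$
\end{lemma}
\begin{proof}
Fix a position $(i,j)$. Let $P(u)$ and $\mathcal M(u)$ be the values obtained when this entry is set to $u$. The derivative in question is the sum, over the $n^2$ positions, of $\E P(\tilde x)-\E P(x)$. All variables below have moments bounded by powers of $n$, so we may ignore the failure of any event that holds w.o.p.

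Adding $v$ to the entry multiplies $\det(H_w^*H_w+\eta_*^2)$ by
\begin{equation}\label{rankone}
|1+vT_{ji}|^2+|v|^2a_ib_j.
\end{equation}
Apply this from $0$ to $u$ and from $u$ to $0$, with the trivial bound $\|G\|\le1/\eta_*$. We get
\begin{equation}\label{crude}
\mathcal M(u)\le C\log^{2p}\bigl(n(1+|u|)\bigr)\,\mathcal M(0).
\end{equation}

Call $u$ {\it good} if, with the entry set to $u$, we have $a_i,b_j,|T_{ji}|\le n^{3\delta}$ at $\eta_*$ for all $w$ in the supports of the $f_l$. Every fixed $u$ is good w.o.p. Indeed, Proposition~\ref{local} and (G2) give $a_i,b_j\le n^{2\delta}\Lambda$ for all $\eta\in[\eta_*,1]$. Moreover, $\partial_\eta G=-G^2$ and (G1) give $|\partial_\eta T_{ji}|\le\sqrt{a_ib_j}/\eta$, which we integrate from $\eta_*$ to $1$.

Let $u$ be good and $|u'-u|\le2\eps$. Since $\eps n^{3\delta}\to0$, formula \eqref{rankone} shows that $\mathcal M(u')$ is comparable to $\mathcal M(u)$, and that
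\begin{equation}\label{deriv}
|\nabla^lP(u')|\le Cn^{3\delta l}\mathcal M(u),\qquad l\le K+1.
\end{equation}
The actual entry has modulus at most $\eps$ with probability at least $1/2$. Hence $\E\mathcal M(0)\le C\E_\theta\mathcal M$.

Condition on the other entries, and assume that $0$ is good. As $3\delta(K+1)\le1$, Lemma~\ref{match} gives
\begin{equation}\label{step1}
\E P(\hat x)-\E P(x)=-\frac tn\,\dd P(0)+O\bigl(n^{-3}\mathcal M(0)\bigr).
\end{equation}
W.o.p.\ $\hat x$ is good and $|\sqrt{t/n}\,g|\le\eps$. Expanding in $g$ and using its rotation invariance, we get
\begin{equation}\label{step2}
\E_gP(\tilde x)-P(\hat x)=\frac tn\,\dd P(\hat x)+O\bigl(t^2n^{-2+12\delta}\mathcal M(\hat x)\bigr).
\end{equation}
It remains to compare $\E\,\dd P(\hat x)$ with $\dd P(0)$. By Lemma~\ref{adm}(i), each of
$$\P\{|\hat x|>\eps\},\qquad|\E\hat x\one_{\{|\hat x|\le\eps\}}|,\qquad\E|\hat x|^2\one_{\{|\hat x|\le\eps\}}$$
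is $O(\eps^{-\alpha}/n)$. On $\{|\hat x|\le\eps\}$ we expand $\dd P$ around $0$ to first order. On the complement we use \eqref{deriv} at $\hat x$, together with \eqref{crude}. This yields
$$|\E\,\dd P(\hat x)-\dd P(0)|\le\eps^{-\alpha}n^{-1+13\delta}\mathcal M(0).$$
Add \eqref{step1} and the expectation of \eqref{step2}. Since $t\eps^{-\alpha}\le\eps=n^{-\nu}$, each position contributes at most $Cn^{-2-\nu+13\delta}\,\E_\theta\mathcal M$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Condition on $\hat A$, and apply Propositions~\ref{density} and~\ref{gdiv} with $H=\hat A-z$. The exceptional event for $\hat A$ contributes $o(1)$, as there are only $n$ eigenvalues. So the conclusion of the theorem holds for $A^1$. In particular, the joint moments of the statistics $\mathcal L_f$ of $A^1$ converge to those of the Ginibre process with intensity $\sigma(z)/\pi$.

By Lemma~\ref{reg}, $\E_1\mathcal M\le C$. Lemma~\ref{swap} with $P=\mathcal M$ and Gronwall's inequality give $\E_\theta\mathcal M\le C$ for all $\theta$. Now apply Lemma~\ref{swap} to $P=\prod_l\mathcal L_{f_l}^*$, and then Lemma~\ref{reg} at $\theta=0$ and $\theta=1$. We obtain
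$$\E_0\prod_{l\le p}\mathcal L_{f_l}-\E_1\prod_{l\le p}\mathcal L_{f_l}\longrightarrow0.$$
If $F=f_1\otimes\dots\otimes f_k$ with smooth factors, then by inclusion--exclusion the sum over distinct indices is a polynomial in linear statistics. This proves the theorem for such $F$. A general $F$ is a uniform limit of linear combinations of such products, all supported in one compact set. The approximation error is controlled by applying the result to a non-negative product function which is at least one on that set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABL} A. Aggarwal, C. Bordenave, P. Lopatto, Mobility edge for L\'evy matrices, arXiv:2210.09458.

\bibitem{ALY} A. Aggarwal, P. Lopatto, H.-T. Yau, GOE statistics for L\'evy matrices, J. Eur. Math. Soc. 23 (2021), 3707--3800.

\bibitem{BAG} G. Ben Arous, A. Guionnet, The spectrum of heavy tailed random matrices, Comm. Math. Phys. 278 (2008), 715--751.

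\bibitem{BCC} C. Bordenave, P. Caputo, D. Chafa\"\i, Spectrum of non-Hermitian heavy tailed random matrices, Comm. Math. Phys. 307 (2011), 513--560.

\bibitem{BG} C. Bordenave, A. Guionnet, Localization and delocalization of eigenvectors for heavy-tailed random matrices, Probab. Theory Related Fields 157 (2013), 885--953.

\bibitem{CES} G. Cipolloni, L. Erd\H os, D. Schr\"oder, Edge universality for non-Hermitian random matrices, Probab. Theory Related Fields 179 (2021), 1--28.

\bibitem{DY} S. Dubova, K. Yang, Bulk universality for complex eigenvalues of real non-symmetric random matrices with iid entries, arXiv:2402.10197.

\bibitem{EPRSY} L. Erd\H os, S. P\'ech\'e, J. Ram\'\i rez, B. Schlein, H.-T. Yau, Bulk universality for Wigner matrices, Comm. Pure Appl. Math. 63 (2010), 895--925.

\bibitem{Esseen} C. G. Esseen, On the Kolmogorov--Rogozin inequality for the concentration function, Z. Wahrsch. Verw. Gebiete 5 (1966), 210--216.

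\bibitem{Grela} J. Grela, Diffusion method in random matrix theory, J. Phys. A 49 (2016), 015201.

\bibitem{IZ} C. Itzykson, J.-B. Zuber, The planar approximation. II, J. Math. Phys. 21 (1980), 411--421.

\bibitem{LTV} G. Livshyts, K. Tikhomirov, R. Vershynin, The smallest singular value of inhomogeneous square random matrices, Ann. Probab. 49 (2021), 1286--1309.

\bibitem{Louvaris} M. Louvaris, Universality of the least singular value and singular vector delocalisation for L\'evy non-symmetric random matrices, arXiv:2204.06399.

\bibitem{MO} A. Maltsev, M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries, Probab. Theory Related Fields; arXiv:2310.11429.

\bibitem{Osman} M. Osman, Bulk universality for sparse complex non-Hermitian random matrices, arXiv:2508.03631.

\bibitem{RT} E. Rebrova, K. Tikhomirov, Coverings of random ellipsoids, and invertibility of matrices with i.i.d.\ heavy-tailed entries, Israel J. Math. 227 (2018), 507--544.

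\bibitem{RV} M. Rudelson, R. Vershynin, The Littlewood--Offord problem and invertibility of random matrices, Adv. Math. 218 (2008), 600--633.

\bibitem{TV} T. Tao, V. Vu, Random matrices: universality of local spectral statistics of non-Hermitian matrices, Ann. Probab. 43 (2015), 782--874.

\bibitem{Vianna} G. Vianna, Hard-edge determinant fields and second-moment universality for random matrix ratios, arXiv:2608.27641.

\end{thebibliography}
\end{document}
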